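\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\,\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\IU}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hc}{\mathsf{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\HS}{\mathrm{HS}}

\title[Correlation energy of trapped fermions]{Correlation energy of trapped fermions determined by classical dynamics on the Fermi surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The random phase approximation is known to give the correlation energy of a mean-field Fermi gas when the gas is homogeneous. This paper proves the corresponding result for $N$ fermions in a confining potential, in any dimension $d\ge2$, for regular positive definite interactions of any strength. With $\hbar=N^{-1/d}$, the ground state energy equals the Hartree energy without self-interaction, plus $\hbar$ times a constant, up to an error $o(\hbar)$. The constant is an integral of Fredholm determinants formed from classical time correlations on the Fermi surface. No spectral gap or closed shell is required. If the periodic trajectories have measure zero, the result also gives the leading term of the difference to the Hartree--Fock energy. The proof measures errors in an inner product of Hilbert--Schmidt type and evaluates it by Weyl's law. It needs three derivatives of the potentials and a regular Fermi surface.
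\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Consider $N$ identical fermions in $\R^d$ with the Hamiltonian
\begin{equation}\label{HN}
H_N=\sum_{j=1}^N\Big(-\frac{\hbar^2}{2}\Delta_{x_j}+V(x_j)\Big)+\frac1N\sum_{i<j}w(x_i-x_j),\qquad \hbar=N^{-1/d},
\end{equation}
acting on the antisymmetric functions in $L^2(\R^{dN})$. In this mean-field scaling the kinetic, external and interaction energies are all of order $N$. Thomas--Fermi theory gives the leading term of the ground state energy $E_N$, see \cite{FLS}. A much more accurate approximation is the Hartree--Fock energy $E_N^{\rm HF}$, the infimum of the energy over Slater determinants. The difference $E_N-E_N^{\rm HF}$ is called the correlation energy.

For the homogeneous electron gas the correlation energy was computed in the random phase approximation (RPA) by Bohm and Pines \cite{BP}, Gell-Mann and Brueckner \cite{GB} and Sawada \cite{Sawada}. For inhomogeneous systems the RPA is formulated by integrating the density response over a coupling constant \cite{LP}. In that form it is a standard method of electronic structure computation \cite{RRJS}.

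The mathematical results concern the torus, with $V=0$ and a completely filled Fermi ball. Hainzl, Porta and Rexze \cite{HPR} treated the second order in $w$. Benedikter, Nam, Porta, Schlein and Seiringer \cite{BNPSS1,BNPSS2} proved the RPA formula for small interactions with nonnegative, compactly supported Fourier transform. The smallness and support conditions were removed in \cite{BPSS,CHN1}, and Christiansen, Hainzl and Nam \cite{CHN2,CHN3} reached the Coulomb potential. These proofs are built on translation invariance: the orbitals are plane waves, particle-hole pairs are sorted by their momentum, and the errors are controlled by counting lattice points.

In a trap the orbitals are unknown and the Fermi level may be highly degenerate. The semiclassical commutator estimates in \cite{FM,DL,CL} bound the density fluctuations of the Fermi sea, and bounds of this kind show that the correlation energy is $O(\hbar)$. We know of no earlier result that determines the coefficient of $\hbar$ for a trapped gas.

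\subsection{Overview of results}
The question studied here is: what is the correlation energy of a confined Fermi gas, and can it be computed from classical mechanics?

Let $E_N^{\rm H}$ be the Hartree energy, which has no exchange term. Let $\Sigma$ be the Fermi surface of Thomas--Fermi theory, a hypersurface in phase space, and let $T_t$ denote composition with the classical flow on $\Sigma$. Theorem~\ref{thm1} shows that
\begin{equation}\label{intro}
E_N=E_N^{\rm H}-\frac{w(0)}2+\frac{\hbar}{2\pi}\int_0^\infty\log\det(1+\Theta_\nu W)\Rd\nu+o(\hbar),
\end{equation}
where $W$ is the integral operator on $L^2(\Sigma)$ with kernel $w(x-x')$ and
\begin{equation}\label{Theta}
\Theta_\nu=1-\frac\nu2\int_{\R}e^{-\nu|t|}\,T_t\Rd t .
\end{equation}
The term of order $\hbar$ is therefore determined by classical time correlations. The formula holds along all $N$, and the classical flow may be chaotic, integrable or periodic. Theorem~\ref{thm2} shows that the part of the integral that is linear in $W$ gives the Hartree--Fock correction, provided the periodic trajectories have measure zero. The nonlinear part is then the correlation energy.

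The approach resembles that of Kammonen, Plech\'a\v{c}, Sandberg and Szepessy \cite{KPSS}, who approximate canonical time correlations of molecules by classical trajectories. They measure the errors in the Hilbert--Schmidt inner product instead of the operator norm, and Weyl's law then turns the errors into phase-space integrals with a few derivatives, however many particles there are. We work with a fermionic ground state $\Psi$. The inner product of two observables $A$ and $B$ is now a multiple of $\operatorname{Re}\langle A\Psi,(H_N-E_N)B\Psi\rangle$. For a noninteracting gas this is a weighted Hilbert--Schmidt inner product. For the interacting gas it is still the expectation of a double commutator, so Weyl's law evaluates it although $\Psi$ is unknown. The density response has a variational characterization in this inner product. Integration over the coupling constant then gives the lower bound in \eqref{intro}, without any bosonization of the true ground state. The upper bound uses a trial state with a bounded number of collective excitations.

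Several ingredients have earlier sources. The coupling constant integration is that of \cite{LP}. Bounds on response functions by double commutators are the sum rule method of nuclear physics \cite{BLM}. That commutators of fluctuation operators become scalars is the basis of the noncommutative central limit theorem \cite{GVV} and of the bosonization of Fermi surfaces, see \cite{DDMS}. The collective pair operators in the trial state follow \cite{Sawada,BNPSS1,CHN1}. The role of periodic trajectories in the clustering of eigenvalues goes back to \cite{DG}.

The results have two limitations compared with what is known on the torus: the Coulomb potential is not covered, and the error $o(\hbar)$ has no rate.

Section~\ref{sec:setup} formulates the problem. Section~\ref{sec:main} states the theorems and derives them from four lemmas, which are proved in Section~\ref{sec:proofs} and Appendix~\ref{app}.

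\section{The Schr\"odinger equation and the Fermi sea}\label{sec:setup}

\subsection{Problem formulation and Weyl quantization}
Throughout, $d\ge2$, the real function $V\in C^3(\R^d)$ tends to $+\infty$ at infinity, and
\begin{equation}\label{wass}
w(x)=\int e^{\IU k\cdot x}\,\hat w(\mathrm dk),\qquad \int(1+|k|^3)\,\hat w(\mathrm dk)<\infty,
\end{equation}
for an even nonnegative measure $\hat w$. Limits are taken as $N\to\infty$, and constants $C$ do not depend on $N$. We write
\[
n=N\hbar=\hbar^{1-d},\qquad h^0=-\tfrac{\hbar^2}2\Delta+V,\qquad \dG(B)=\sum_{j=1}^NB_j,
\]
where $B_j$ is the one-particle operator $B$ acting on $x_j$. Note that $n\to\infty$.

Choose an orthonormal basis $\varphi_\alpha$ of $L^2(\hat w)$ of functions with bounded support and $\varphi_\alpha(-k)=\overline{\varphi_\alpha(k)}$. Put $f_\alpha(x)=\int\overline{\varphi_\alpha(k)}e^{\IU k\cdot x}\hat w(\mathrm dk)$, and add zero functions if the basis is finite. The $f_\alpha$ are real and smooth with bounded derivatives, and Parseval's identity gives
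\begin{equation}\label{fa}
w(x-y)=\sum_{\alpha}f_\alpha(x)f_\alpha(y),\qquad \sum_\alpha f_\alpha^2=w(0),\qquad\sum_\alpha|\nabla f_\alpha|^2=-\Delta w(0).
\end{equation}

\medskip\noindent{\it Notation and Weyl calculus.}
We use sequences $B=(B_N)$ of one-particle operators with kernels
\[
B_N(x,y)=\hbar^{-d}\,\tilde b_N\Big(\frac{x+y}2,\frac{x-y}\hbar\Big),
\]
where the $\tilde b_N(x,\eta)$ are supported in a fixed compact set. For $j=0,1,2$ we say that $B\in\cS_j$ if the derivatives of $\tilde b_N$ of order at most $j$ in $x$ and at most $\max(j-1,0)$ in $\eta$ are continuous and converge uniformly. We say that $B\in\cS_\infty$ if this holds for all derivatives. The symbol of $B$ is $b(x,p)=\int\tilde b(x,\eta)e^{-\IU p\cdot\eta}\Rd\eta$, where $\tilde b=\lim\tilde b_N$. Schur's test gives
\begin{equation}\label{schur}
\|B_N\|\le\int\sup_x|\tilde b_N(x,\eta)|\Rd\eta\le C.
\end{equation}
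Let $\cS$ be the set of real symbols $a$ with $\tilde a\in C_c^\infty(\R^{2d})$. The Weyl quantization $\hat a$ of $a\in\cS$ is the self-adjoint element of $\cS_\infty$ with $\tilde a_N=\tilde a$. On a compact set, every real $C^j$ function is a $C^j$ limit of elements of $\cS$. The Poisson bracket is $\{a,b\}=\nabla_pa\cdot\nabla_xb-\nabla_xa\cdot\nabla_pb$.

\begin{lemma}\label{calc}
Let $h=-\frac{\hbar^2}2\Delta+U_N$, where $U_N\to U$ in $C^3_{\rm loc}$, and let $f$ be smooth.
\begin{enumerate}
\item The class $\cS_0$ is closed under products, and the symbols multiply.
\item The map $B\mapsto\dot B:=\frac\IU\hbar[h,B]$ takes $\cS_\infty$ to $\cS_2$ and $\cS_2$ to $\cS_1$.
\item The map $B\mapsto\frac\IU\hbar[f,B]$ preserves each class.
\item The bracket $\frac\IU\hbar[B,B']$ takes $\cS_1\times\cS_1$ to $\cS_0$ and $\cS_\infty\times\cS_\infty$ to $\cS_\infty$.
\end{enumerate}
The symbols in {\rm(2)--(4)} are $\{\frac12|p|^2+U,b\}$, $\{f,b\}$ and $\{b,b'\}$.
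\end{lemma}

\begin{proof}
As in \cite{KPSS}, composition with a function of $x$ is a multiplication in the variables $(x,\eta)$. With $x_\pm=x\pm\hbar\eta/2$, the operator $\dot B$ corresponds to
\[
-\IU\nabla_x\cdot\nabla_\eta\tilde b_N+\frac\IU\hbar\big(U_N(x_+)-U_N(x_-)\big)\tilde b_N .
\]
The difference quotient equals $\int_{-1/2}^{1/2}\eta\cdot\nabla U_N(x+s\hbar\eta)\Rd s$, and its $\eta$-gradient is $\frac12(\nabla U_N(x_+)+\nabla U_N(x_-))$. Both converge locally uniformly with two $x$-derivatives. This proves (2), and (3) is similar. The product $BB'$ corresponds to
\[
\int\tilde b_N\big(x+\tfrac\hbar2(\eta-\eta'),\eta'\big)\,\tilde b'_N\big(x-\tfrac\hbar2\eta',\eta-\eta'\big)\Rd\eta',
\]
and $B'B$ to the same integral with $\hbar$ replaced by $-\hbar$ in the two shifts. This gives (1), and the fundamental theorem of calculus gives (4).
\end{proof}

\subsection{The Hartree state and its classical approximation}
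The Hartree energy is
\[
E_N^{\rm H}=\min\Big\{\Tr h^0\gamma+\frac1{2N}\sum_\alpha(\Tr f_\alpha\gamma)^2:\ 0\le\gamma\le1,\ \Tr\gamma=N\Big\}.
\]
By \eqref{fa} the second term is the direct interaction energy. A minimizer exists since $h^0$ has compact resolvent, and by convexity it can be chosen with real kernel. We fix such a $\gamma$ and set
\[
\rho_N(x)=N^{-1}\gamma(x,x),\qquad U_N=V+w*\rho_N,\qquad h=-\tfrac{\hbar^2}2\Delta+U_N.
\]
Let $\mu_N$ be the $N$th eigenvalue of $h$, and define
\[
\tilde h=\hbar^{-1}(h-\mu_N),\qquad \Pi_s=\one(|\tilde h|\le s).
\]
The first variation shows that $\gamma$ also minimizes $\Tr h\gamma$, so $\one(\tilde h<0)\le\gamma\le\one(\tilde h\le0)$. Completing the square in \eqref{HN} gives the exact identity
\begin{equation}\label{square}
H_N=E_N^{\rm H}-\frac{w(0)}2+\hbar\,\cH,\qquad \cH=K+\frac12\sum_\alpha X_\alpha^2,
\end{equation}
where
\[
K=\dG(\tilde h)-\Tr\tilde h\gamma,\qquad X_\alpha=n^{-1/2}\big(\dG(f_\alpha)-\Tr f_\alpha\gamma\big).
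\]
The problem is thus to find the limit of $\cE_N:=\inf\operatorname{spec}\cH$.

The classical counterpart of $\gamma$ is the solution of the Thomas--Fermi equation
\begin{equation}\label{TF}
\rho(x)=(2\pi)^{-d}\big|\{p:\hc(x,p)<\mu\}\big|,\qquad \hc=\tfrac12|p|^2+U,\qquad U=V+w*\rho,
\end{equation}
with $\int\rho=1$. This is the Euler--Lagrange equation of a strictly convex functional, so its solution is unique, cf.\ \cite{Lieb,FLS}. The Fermi sea is $\cF=\{\hc<\mu\}$. The following form of Weyl's law is standard.

\begin{lemma}\label{weyl}
The difference $U_N-U$ tends to zero uniformly with three derivatives, $\mu_N\to\mu$, and $\Tr\Pi_s=o(N)$ for each $s$. For $B\in\cS_0$ and bounded continuous $g$,
\[
N^{-1}\Tr\gamma B\to(2\pi)^{-d}\int_\cF b\Rd x\Rd p,\qquad N^{-1}\Tr\gamma g\to\int g\rho\Rd x .
\]
\end{lemma}

\begin{proof}
Comparison with the $N$ lowest eigenfunctions of $h^0$ gives $\Tr h^0\gamma\le CN$. Along a subsequence, $\gamma/N$ therefore has a Wigner measure $(2\pi)^{-d}F\Rd x\Rd p$ of mass one with $0\le F\le1$, and its marginal $\rho'$ is the narrow limit of $\rho_N$, see \cite{LiP}. By \eqref{wass} and dominated convergence, $w*\rho_N\to w*\rho'$ uniformly with three derivatives. Let $\hc'=\frac12|p|^2+V+w*\rho'$. The min-max principle and Weyl's law for the counting function \cite[Section XIII.15]{RS} give
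\[
N^{-1}\Tr\one(h\le E)\to(2\pi)^{-d}|\{\hc'\le E\}| .
\]
The limit is continuous in $E$ and strictly increasing where it is positive. Hence $\mu_N$ converges to some $\mu'$, $\Tr\Pi_s=o(N)$, and $N^{-1}\Tr h\gamma\to(2\pi)^{-d}\int_{\{\hc'<\mu'\}}\hc'$. Lower semicontinuity gives $\int\hc'F\le\int_{\{\hc'<\mu'\}}\hc'$, so $F=\one_{\{\hc'<\mu'\}}$ by the bathtub principle. Thus $\rho'$ solves \eqref{TF}, and the whole sequence converges. The bound \eqref{schur} extends the convergence from smooth symbols to $\cS_0$.
\end{proof}

We will assume that $\mu$ is a regular value of $U$. Then $\Sigma=\{\hc=\mu\}$ is a compact hypersurface, and the $C^2$ flow
\[
\dot x_t=p_t,\qquad\dot p_t=-\nabla U(x_t)
\]
has no equilibrium on it. The flow preserves the measure $\mathrm d\sigma=(2\pi)^{-d}|\nabla\hc|^{-1}\mathrm dS$ on $\Sigma$. Write $(a,b)_\Sigma$ and $\|a\|_\Sigma$ for the inner product and norm of $L^2(\sigma)$, and let $\dot a=\{\hc,a\}$. For real $C^1$ functions the divergence theorem gives
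\begin{equation}\label{stokes}
(2\pi)^{-d}\int_\cF\{a,b\}\Rd x\Rd p=(a,\dot b)_\Sigma .
\end{equation}
The operators $T_ta=a(x_t,p_t)$ form a unitary group $e^{\IU t\cA}$ on $L^2(\sigma)$, and \eqref{Theta} reads $\Theta_\nu=\cA^2(\cA^2+\nu^2)^{-1}$. By \eqref{fa}, the operator $W=\sum_\alpha f_\alpha(f_\alpha,\cdot)_\Sigma$ is nonnegative and of trace class. We define
\begin{equation}\label{Exc}
\cE_{\rm xc}=\frac1{2\pi}\int_0^\infty\log\det(1+\Theta_\nu W)\Rd\nu,\qquad \cE_{\rm x}=\frac1{2\pi}\int_0^\infty\Tr(\Theta_\nu W)\Rd\nu .
\end{equation}
Since $\Tr(T_tW)=\int_\Sigma w(x_t-x_0)\Rd\sigma$,
\[
0\le\cE_{\rm xc}\le\cE_{\rm x}=\frac1{2\pi}\int_0^\infty\int_\Sigma\frac{w(0)-w(x_t-x_0)}{t^2}\Rd\sigma\Rd t<\infty .
\]

\subsection{Demonstration on two solvable models}
The following models lie outside our assumptions. They serve only as checks of \eqref{Exc}.

For free motion on the three-dimensional torus, $\Theta_\nu$ multiplies $e^{\IU k\cdot x}$ by $(k\cdot p)^2/((k\cdot p)^2+\nu^2)$. The average of this factor over the Fermi sphere $|p|=p_F$ is $1-s\arctan(1/s)$, with $s=\nu/(p_F|k|)$. The determinant becomes a product over $k$, and we recover the form of the RPA energy in \cite{BNPSS2}.

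Next let $V=|x|^2/2$ and take the interaction to be $\frac c{2N}|\sum_jx_j|^2$. It changes the frequency of the center of mass from $1$ to $\sqrt{1+c}$, and so raises the ground state energy by exactly $\frac{d\hbar}2(\sqrt{1+c}-1)$. Here $f_\alpha=\sqrt c\,x_\alpha$ and $\det(1+\Theta_\nu W)=(1+c/(1+\nu^2))^d$, so $\hbar\cE_{\rm xc}$ has the same value. In this model all trajectories are periodic and the Fermi level has multiplicity of order $n$.

\section{Time correlations and the ground state energy}\label{sec:main}

\subsection{Particle-hole operators}
Let $u_j$ be a real orthonormal basis of eigenfunctions of $\tilde h$, with eigenvalues $e_j$, in which $\gamma$ is diagonal. Consider the projections $P$ onto $N$ of the $u_j$ that satisfy $\one(\tilde h<0)\le P\le\one(\tilde h\le0)$. We fix one that minimizes $\sum_\alpha m_\alpha^2$, where
\[
m_\alpha=n^{-1/2}\Tr(P-\gamma)f_\alpha .
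\]
Let $\Phi$ be its Slater determinant, $P^\perp=1-P$ and $\cN=\dG(P^\perp)$. In terms of the occupation numbers $\mathsf n_j$ of the $u_j$,
\begin{equation}\label{K}
K=\sum_{Pu_j=0}e_j\mathsf n_j+\sum_{Pu_j=u_j}|e_j|(1-\mathsf n_j).
\end{equation}
Hence
\begin{equation}\label{NK}
K\ge0,\qquad K\Phi=0,\qquad \cN\le\Tr\Pi_s+K/s\quad\text{for }s>0 .
\end{equation}

Let $\kk$ be the space of operators $B=P^\perp BP$ with the Hilbert--Schmidt inner product $\langle B,B'\rangle_\kk=n^{-1}\Tr B^*B'$. For $B\in\kk$ put $c^*(B)=n^{-1/2}\dG(B)$, and let $c(B)$ be its adjoint. For any bounded $B$,
\begin{equation}\label{split}
\dG(B)-\Tr PB=\sqrt n\,\big(c^*(P^\perp BP)+c(P^\perp B^*P)\big)+G(B),
\end{equation}
where $G(B)=\dG(PBP+P^\perp BP^\perp)-\Tr PB$. The operator $G(B)$ acts on the $\cN$ particles outside $P$ and on the $\cN$ holes inside $P$. We use the standard bounds, see \cite[Lemma 3.1]{BPS},
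\begin{equation}\label{cb}
\begin{gathered}
\max\big(\|c(B)\Psi\|,\|c^*(B)\Psi\|\big)\le\|B\|_\kk\|(\cN+1)^{1/2}\Psi\|,\\
\|G(B)\Psi\|\le2\|B\|\,\|\cN\Psi\| .
\end{gathered}
\end{equation}
The operators $c^*(B)$ commute with each other and raise $\cN$ by one. Moreover $c(B)\Phi=0$ and
\begin{equation}\label{ccr}
[c(B),c^*(B')]=\langle B,B'\rangle_\kk+n^{-1}G([B^*,B']).
\end{equation}
The formula $\Omega B=[\tilde h,B]$ defines a nonnegative self-adjoint operator on $\kk$, and $B\mapsto c^*(B)\Phi$ is an isometry that intertwines $\Omega$ and $K$. With $g_\alpha=P^\perp f_\alpha P$ we have
\begin{equation}\label{XPhi}
X_\alpha\Phi=m_\alpha\Phi+c^*(g_\alpha)\Phi .
\end{equation}

\subsection{Response functions}
For $r\ge1$ and $\lambda\in[0,1]$ let
\[
\cH^r_\lambda=K+\frac\lambda2\sum_{\alpha\le r}X_\alpha^2 .
\]
This operator has compact resolvent. Let $\cE_N^r(\lambda)$ be its lowest eigenvalue, $\Psi$ a normalized ground state and $L=\cH_\lambda^r-\cE_N^r(\lambda)\ge0$. The quantum response matrix at the imaginary frequency $\IU\nu$, $\nu>0$, is
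\[
\chi_N^\lambda(\nu)_{\alpha\beta}=2\operatorname{Re}\Big\langle X_\alpha\Psi,\frac L{L^2+\nu^2}X_\beta\Psi\Big\rangle,\qquad \alpha,\beta\le r .
\]
Since $\int_0^\infty2\omega(\omega^2+\nu^2)^{-1}\Rd\nu=\pi$ for $\omega>0$,
\begin{equation}\label{fdt}
\|X_\alpha\Psi\|^2\ge\frac1\pi\int_0^\infty\chi_N^\lambda(\nu)_{\alpha\alpha}\Rd\nu .
\end{equation}
For $\lambda=0$ we take $\Psi=\Phi$, and then \eqref{XPhi} gives
\begin{equation}\label{chi0}
\chi_N^0(\nu)_{\alpha\beta}=\Big\langle g_\alpha,\frac{2\Omega}{\Omega^2+\nu^2}g_\beta\Big\rangle_\kk .
\end{equation}
The classical response matrix is the nonnegative symmetric $r\times r$ matrix
\[
\chi^r(\nu)_{\alpha\beta}=(f_\alpha,\Theta_\nu f_\beta)_\Sigma .
\]
As $r\to\infty$, $\det(1+\chi^r(\nu))$ increases to $\det(1+\Theta_\nu W)$ and $\Tr\chi^r(\nu)$ increases to $\Tr(\Theta_\nu W)$.

\subsection{Assumptions and theorems}

\begin{assumption}\label{A1}
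The dimension is $d\ge2$, the potential $V\in C^3(\R^d)$ tends to $+\infty$ at infinity, $w$ satisfies \eqref{wass} with $\hat w\ge0$, and $\nabla U\ne0$ on the set $\{U=\mu\}$.
\end{assumption}

The last condition holds, for instance, if the Hessian of $V$ is everywhere larger than $-\Delta w(0)$, since $U$ is then strictly convex.

\begin{assumption}\label{A2}
The set of points of $\Sigma$ with a periodic trajectory has $\sigma$-measure zero.
\end{assumption}

\begin{theorem}\label{thm1}
Under Assumption~\ref{A1}, the ground state energy of \eqref{HN} satisfies
\[
E_N=E_N^{\rm H}-\frac{w(0)}2+\hbar\,\cE_{\rm xc}+o(\hbar).
\]
\end{theorem}

\begin{theorem}\label{thm2}
Under Assumptions~\ref{A1} and \ref{A2},
\[
E_N^{\rm HF}=E_N^{\rm H}-\frac{w(0)}2+\hbar\,\cE_{\rm x}+o(\hbar).
\]
Consequently the correlation energy is
\[
E_N-E_N^{\rm HF}=\frac\hbar{2\pi}\int_0^\infty\Big(\log\det(1+\Theta_\nu W)-\Tr(\Theta_\nu W)\Big)\Rd\nu+o(\hbar).
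\]
\end{theorem}

The last integral is strictly negative unless $w$ is constant, since then $\cE_{\rm x}>0$ and $\log(1+t)<t$ for $t>0$.

\subsection{Structure of the proofs}
The theorems follow from four lemmas, all under Assumption~\ref{A1}. The first counts the levels near the Fermi energy.

\begin{lemma}\label{levels}
We have $\Tr\Pi_1\le Cn$. If Assumption~\ref{A2} also holds, then
\[
\lim_{s\to0}\limsup_{N\to\infty}n^{-1}\Tr\Pi_s=0.
\]
\end{lemma}

The second shows that $\Phi$ is an adequate replacement for $\gamma$, also when the Fermi level is degenerate.

\begin{lemma}\label{reference}
We have $\sum_\alpha m_\alpha^2\to0$ and $\sum_\alpha\langle g_\alpha,\Omega g_\alpha\rangle_\kk\le C$. The numbers $\beta_r=\sup_N\sum_{\alpha>r}\|g_\alpha\|_\kk^2$, $r\ge0$, are finite and tend to zero as $r\to\infty$.
\end{lemma}

The third compares the quantum and the classical response, and is the main step.

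\begin{lemma}\label{response}
Fix $r$, $\lambda\in[0,1]$ and $\nu>0$. For any sequence of ground states of $\cH^r_\lambda$ and any $\alpha\le r$,
\begin{equation}\label{resp1}
\liminf_{N\to\infty}\chi_N^\lambda(\nu)_{\alpha\alpha}\ge\big[\chi^r(\nu)(1+\lambda\chi^r(\nu))^{-1}\big]_{\alpha\alpha}.
\end{equation}
Moreover, for all $y\in\R^r$,
\begin{equation}\label{resp2}
\limsup_{N\to\infty}y\cdot\chi_N^0(\nu)y\le y\cdot\chi^r(\nu)y .
\end{equation}
\end{lemma}

The fourth is obtained from \eqref{resp2} with a trial state.

\begin{lemma}\label{trial}
We have $\limsup_{N\to\infty}\cE_N\le\cE_{\rm xc}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By \eqref{square} and Lemma~\ref{trial}, it remains to prove that $\liminf\cE_N\ge\cE_{\rm xc}$. We have $\cE_N\ge\cE_N^r(1)$. The function $\cE_N^r$ is concave and Lipschitz, and $\cE_N^r(0)=0$. At a point of differentiability its derivative is $\frac12\sum_{\alpha\le r}\|X_\alpha\Psi\|^2$, for any ground state $\Psi$ of $\cH^r_\lambda$. Fatou's lemma, \eqref{fdt} and \eqref{resp1} therefore give
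\[
\begin{split}
\liminf_{N\to\infty}\cE_N&\ge\frac1{2\pi}\int_0^1\int_0^\infty\Tr\big[\chi^r(\nu)(1+\lambda\chi^r(\nu))^{-1}\big]\Rd\nu\Rd\lambda\\
&=\frac1{2\pi}\int_0^\infty\log\det(1+\chi^r(\nu))\Rd\nu .
\end{split}
\]
Let $r\to\infty$ and use monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We first show that
\begin{equation}\label{glim}
\|g_\alpha\|_\kk^2\to\frac1\pi\int_0^\infty(f_\alpha,\Theta_\nu f_\alpha)_\Sigma\Rd\nu .
\end{equation}
The lower bound follows from \eqref{chi0}, \eqref{resp1} with $\lambda=0$ and Fatou's lemma. For the upper bound, note that a particle-hole pair of energy at most $s$ has its hole in the range of $\Pi_s$. Hence
\begin{equation}\label{low}
\|\one(\Omega\le s)g_\alpha\|_\kk^2\le n^{-1}\Tr(\Pi_sf_\alpha^2).
\end{equation}
For $\omega>s$ and $\nu_0>0$ we have $\frac1\pi\int_{\nu_0}^\infty2\omega(\omega^2+\nu^2)^{-1}\Rd\nu\ge1-\nu_0/s$. Thus
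\[
\|g_\alpha\|_\kk^2\le\frac1\pi\int_{\nu_0}^\infty\chi_N^0(\nu)_{\alpha\alpha}\Rd\nu+\frac{\beta_0\nu_0}s+\frac{w(0)}n\Tr\Pi_s .
\]
By Lemma~\ref{reference} the integrand is at most $C\nu^{-2}$. Let $N\to\infty$, using \eqref{resp2}, then $\nu_0\to0$, and then $s\to0$, using Lemma~\ref{levels}. This proves \eqref{glim}.

By \eqref{XPhi}, \eqref{glim} and Lemma~\ref{reference},
\[
\langle\Phi,\cH\Phi\rangle=\frac12\sum_\alpha\big(m_\alpha^2+\|g_\alpha\|_\kk^2\big)\to\cE_{\rm x}.
\]
Conversely, let $\Phi'$ be Slater determinants, with projections $P'$, such that $\langle\Phi',\cH\Phi'\rangle\le C$. By \eqref{NK},
\[
\|P-P'\|_{\HS}^2=2\langle\Phi',\cN\Phi'\rangle\le2\Tr\Pi_s+2C/s
\]
for every $s>0$, so $\|P-P'\|^2_{\HS}=o(n)$ by Lemma~\ref{levels}. The variance of $X_\alpha$ in $\Phi'$ is therefore
\[
n^{-1}\|(1-P')f_\alpha P'\|_{\HS}^2=\|g_\alpha\|_\kk^2+o(1).
\]
Since $K\ge0$, Fatou's lemma and \eqref{glim} give $\liminf\langle\Phi',\cH\Phi'\rangle\ge\cE_{\rm x}$. The theorem now follows from \eqref{square} and Theorem~\ref{thm1}.
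\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{levels}}
We derive a Hilbert--Schmidt estimate, pass to the classical limit, and then localize along trajectories.

\medskip\noindent{\it Step 1. A Hilbert--Schmidt estimate.}
Let $a\in\cS$ and $A=\hat a$, with matrix elements $A_{ij}$ in the basis $u_j$. Fix $0<s\le s'$. By Lemma~\ref{weyl}, the projection $\one(\tilde h\le E)$ differs from $\gamma$ by $o(N)$ in trace norm, uniformly for $|E|\le2s'$. Lemmas~\ref{calc} and \ref{weyl} and \eqref{stokes} then give
\[
2\sum_{e_i\le E<e_j}(e_j-e_i)|A_{ij}|^2=\hbar\Tr\Big(\one(\tilde h\le E)\,\frac\IU\hbar[\dot A,A]\Big)=n\big(\|\dot a\|_\Sigma^2+o(1)\big).
\]
We have $\dot A_{ij}=\IU(e_i-e_j)A_{ij}$, so integration over $|E|\le2s'$ yields
\[
\|\Pi_{2s'}\dot A\Pi_{2s'}\|_{\HS}^2\le4s'n\big(\|\dot a\|_\Sigma^2+o(1)\big).
\]
If $|e_i|>2s'$ and $|e_j|\le s$, then $|\dot A_{ij}|\le|\ddot A_{ij}|/s'$. Consequently
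\begin{equation}\label{win}
\Tr(\Pi_s\dot A^2)\le4s'n\big(\|\dot a\|_\Sigma^2+o(1)\big)+(s')^{-2}\Tr(\Pi_s\ddot A^2).
\end{equation}

\medskip\noindent{\it Step 2. The classical limit.}
The eigenfunctions in the range of $\Pi_s$ satisfy $\langle u_j,h^0u_j\rangle\le C$. Along a subsequence on which $\Pi_s\ne0$, the operators $\Pi_s/\Tr\Pi_s$ therefore have a Wigner probability measure. It is supported on $\Sigma$, because $\|(h-\mu_N)\Pi_s\|\to0$. It is invariant under the flow, because $\Tr(\Pi_s\dot A)=0$ for all $a\in\cS$.

There is no equilibrium on $\Sigma$. Approximating multiples of the coordinate functions, we find finitely many $a_l\in\cS$ with $\sum_l\dot a_l^2\ge1$ on $\Sigma$. Choose $s=s'\ge1$ so that $\sum_l\ddot a_l^2\le s^2/2$ on $\Sigma$. Suppose that $n^{-1}\Tr\Pi_s\to\infty$ along a subsequence. Summing \eqref{win} over $l$, dividing by $\Tr\Pi_s$ and passing to the limit gives $1\le\frac12$. Hence $\Tr\Pi_1\le\Tr\Pi_s\le Cn$.

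\medskip\noindent{\it Step 3. Localization along trajectories.}
Let $s\le1$. Take a subsequence along which $n^{-1}\Tr\Pi_s$ tends to its upper limit and $n^{-1}\Pi_s$ has a Wigner measure $\tau$. This is an invariant measure on $\Sigma$ whose mass is that upper limit. By \eqref{win} and approximation, all real $a\in C^2$ and all $s'\ge s$ satisfy
\begin{equation}\label{tau}
\int\dot a^2\Rd\tau\le4s'\int\dot a^2\Rd\sigma+(s')^{-2}\int\ddot a^2\Rd\tau .
\end{equation}
Fix a nonzero real $\psi\in C_c^\infty(-\frac12,\frac12)$ and put $c_0=\sqrt2\,\|\psi''\|_{L^2}/\|\psi'\|_{L^2}$. Suppose that $z\in\Sigma$ is not periodic with period at most $T$. Then $z$ is the center of a $C^2$ flow box with coordinates $(t,y)$, $|t|<T/2$. In this box, invariance gives $\tau=\mathrm dt\otimes\tau^\perp$ and $\sigma=\mathrm dt\otimes\sigma^\perp$. Insert $a=T\psi(t/T)\zeta(y)$ and $s'=c_0/T$ in \eqref{tau}, with $\zeta$ smooth and compactly supported. The last term is half of the left-hand side, so
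\[
\int\zeta^2\Rd\tau^\perp\le\frac{8c_0}T\int\zeta^2\Rd\sigma^\perp .
\]
Thus $\tau\le8c_0T^{-1}\sigma$ near $z$, provided $s\le c_0/T$.

By compactness there is $T_0>0$ such that no trajectory on $\Sigma$ has period at most $T_0$. For $s\le c_0/T_0$ it follows that $\tau\le C\sigma$ on all of $\Sigma$. Under Assumption~\ref{A2} the periodic points are then a $\tau$-null set. At all other points we may take $T=c_0/s$, which gives $\tau(\Sigma)\le8s\,\sigma(\Sigma)$. \qed

\subsection{Proof of Lemma~\ref{response}}
We introduce the inner product, evaluate it by Weyl's law, estimate the nonlinear remainder, and apply two variational inequalities. Expectations $\langle\,\cdot\,\rangle$ are taken in the ground state $\Psi$, and all sums over $\alpha$ and $\beta$ run to $r$.

\medskip\noindent{\it Step 1. The inner product.}
Put $\epsilon=\hbar/N$ and
\[
M(B)=N^{-1}\dG(B),\qquad Y_\alpha=\epsilon^{1/2}X_\alpha=M(f_\alpha)-N^{-1}\Tr f_\alpha\gamma .
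\]
For $N$-particle operators define
\[
\{A,B\}_N=\frac\IU\epsilon[A,B],\qquad DA=\IU[\cH_\lambda^r,A].
\]
Both operations obey the Leibniz rule. For one-particle operators $B$ and $B'$,
\begin{equation}\label{DM}
\begin{gathered}
\{M(B),M(B')\}_N=M\big(\tfrac\IU\hbar[B,B']\big),\\
DM(B)=M(\dot B)+R(B),\qquad R(B)=\frac\lambda2\sum_\alpha\big(Y_\alpha C_\alpha+C_\alpha Y_\alpha\big),
\end{gathered}
\end{equation}
where $C_\alpha=M(\frac\IU\hbar[f_\alpha,B])$. In particular $DY_\alpha=M(\dot F_\alpha)$, with
\[
\dot F_\alpha=\tfrac\IU\hbar[h,f_\alpha]=-\tfrac{\IU\hbar}2(\nabla\cdot\nabla f_\alpha+\nabla f_\alpha\cdot\nabla).
\]
The functions $f_\alpha$ and the elements of $\cS_2$ preserve the domain of $h$, since their commutators with $h$ are $h$-bounded and bounded, respectively. Polynomials in the corresponding operators $M(\cdot)$ therefore preserve the domain of $L$. For self-adjoint polynomials $A$ and $B$ of this kind we define
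\begin{equation}\label{q}
q(A,B)=\frac2\epsilon\operatorname{Re}\langle A\Psi,LB\Psi\rangle=\big\langle\{DB,A\}_N\big\rangle .
\end{equation}
The second equality uses $L\Psi=0$. The form $q$ is symmetric and nonnegative, and it is unchanged when constants are added to $A$ or $B$. For $\lambda=0$ it is a weighted Hilbert--Schmidt inner product: $q(M(B),M(B))=2\|\Omega^{1/2}P^\perp BP\|_\kk^2$.

\medskip\noindent{\it Step 2. Evaluation by Weyl's law.}
By Lemma~\ref{reference}, $\langle K\rangle\le\cE_N^r(\lambda)\le\langle\Phi,\cH\Phi\rangle\le C$. This has two consequences. First, $\langle M(h)\rangle\le C$, and hence
\begin{equation}\label{DY}
\|DY_\alpha\Psi\|^2\le\langle M(\dot F_\alpha^2)\rangle\le C .
\end{equation}
Second, $\langle\cN\rangle\le Cn$ by \eqref{NK} and Lemma~\ref{levels}. Since $\cN\le N$ and $\|P^\perp BP\|_{\HS}\le\sqrt N\|B\|$, \eqref{split} and \eqref{cb} give
\begin{equation}\label{lln}
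\big\|\big(M(B)-N^{-1}\Tr PB\big)\Psi\big\|\le C\hbar^{1/2}\|B\|
\end{equation}
for every bounded $B$.

We say that a sequence $A$ of $N$-particle operators is \emph{concentrated at} the number $\pi(A)$ if it is uniformly bounded and $(A-\pi(A))\Psi\to0$. Sums and products of such sequences are concentrated at the sums and products of the numbers. We have $\|P-\gamma\|_1=o(N)$. Hence, by \eqref{lln} and Lemma~\ref{weyl}:
\begin{itemize}
\item $M(B)$ is concentrated at $(2\pi)^{-d}\int_\cF b$ for $B\in\cS_0$;
\item $M(g)$ is concentrated at $\int g\rho$ for bounded continuous $g$;
\item $Y_\alpha$ is concentrated at $0$.
\end{itemize}

Let $A$ and $B$ each be either a self-adjoint element of $\cS_2$ or a real linear combination of $f_1,\dots,f_r$, with symbols $a$ and $b$. We claim that
\begin{equation}\label{qlim}
q(M(A),M(B))\to(\dot a,\dot b)_\Sigma+\lambda\sum_\alpha(f_\alpha,\dot a)_\Sigma(f_\alpha,\dot b)_\Sigma .
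\end{equation}
Suppose first that $B\in\cS_2$, and insert \eqref{DM} in \eqref{q}. By Lemma~\ref{calc} and \eqref{stokes}, $\{M(\dot B),M(A)\}_N$ is concentrated at $(\dot b,\dot a)_\Sigma$. Expand $\{R(B),M(A)\}_N$ by the Leibniz rule. The terms that keep a factor $Y_\alpha$ are concentrated at $0$. The other terms are products of $C_\alpha$ and $\{Y_\alpha,M(A)\}_N$, which are concentrated at $(f_\alpha,\dot b)_\Sigma$ and $(f_\alpha,\dot a)_\Sigma$. This proves \eqref{qlim} when $B\in\cS_2$, and by symmetry when $A\in\cS_2$.

If $a$ and $b$ are both functions of $x$, then $q(M(A),M(B))=\langle M(\nabla a\cdot\nabla b)\rangle$. By \eqref{stokes} this tends to $(\dot a,\dot b)_\Sigma$. The sum in \eqref{qlim} vanishes in this case, since $\dot a$ is odd in $p$.

\medskip\noindent{\it Step 3. Estimation of the remainder.}
Let $a\in\cS$ be even in $p$, and let $R=R(\hat a)$. We show that
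\begin{equation}\label{qR}
q(R,R)\to0 .
\end{equation}
Since $\dot a$ is odd, $C_\alpha$ is concentrated at $(f_\alpha,\dot a)_\Sigma=0$. Thus $R$ is a sum of products of two factors that are both concentrated at $0$.

Let $S$ be one of the operators $Y_\beta$, $DY_\beta$, or $M(B)$ with $B\in\cS_1$. Then $\{S,Y_\alpha\}_N$ and $\{S,C_\alpha\}_N$ are concentrated. For $S=Y_\beta$ and $S=M(B)$ this follows from Lemma~\ref{calc}. For $S=DY_\beta$, the first bracket is $M(\nabla f_\beta\cdot\nabla f_\alpha)$, and the second belongs to $M(\cS_2)$ by the Jacobi identity and Lemma~\ref{calc}. The Leibniz rule now shows that $\{S,R\}_N$ is concentrated at $0$.

Next,
\[
DR=\frac\lambda2\sum_\alpha\big((DY_\alpha)C_\alpha+C_\alpha(DY_\alpha)+Y_\alpha(DC_\alpha)+(DC_\alpha)Y_\alpha\big).
\]
By \eqref{DM}, this is a finite sum of products of operators $S$. Therefore $\{DR,R\}_N$ is a finite sum of such products in which one factor $S$ is replaced by $\{S,R\}_N$. All these products are concentrated at $0$, except
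\[
(DY_\alpha)\{C_\alpha,R\}_N\qquad\text{and}\qquad\{C_\alpha,R\}_N(DY_\alpha),
\]
which contain an unbounded factor. Their expectations are bounded by $\|DY_\alpha\Psi\|\,\|\{C_\alpha,R\}_N\Psi\|$, which tends to zero by \eqref{DY}. This proves \eqref{qR}.

\medskip\noindent{\it Step 4. Two variational inequalities.}
Let $y\in\R^r$ and $a\in\cS$. Put
\[
f=\sum_\alpha y_\alpha f_\alpha,\quad Y=\sum_\alpha y_\alpha Y_\alpha,\quad Z=M(\hat a),\quad \xi=\epsilon^{-1/2}Y\Psi,\quad\zeta=\epsilon^{-1/2}Z\Psi .
\]
Then $\IU L\zeta=\epsilon^{-1/2}(DZ)\Psi$, and this vector lies in the domain of $L$. By the spectral theorem,
\[
\Big\langle\xi,\frac L{L^2+\nu^2}\xi\Big\rangle\ge2\operatorname{Re}\langle\xi,L\zeta\rangle-\nu^2\|L^{1/2}\zeta\|^2-\|L^{3/2}\zeta\|^2 .
\]
Equivalently,
\begin{equation}\label{var1}
y\cdot\chi_N^\lambda(\nu)y\ge2q(Y,Z)-\nu^2q(Z,Z)-q(DZ,DZ).
\end{equation}
For an upper bound write $\xi=\xi_1+\IU L\zeta$. In the spectral representation of $L$, Cauchy's inequality gives $|\xi_1+\IU\omega\zeta|^2\le(\nu^2+\omega^2)(\nu^{-2}|\xi_1|^2+|\zeta|^2)$. Hence
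\begin{equation}\label{var2}
y\cdot\chi_N^\lambda(\nu)y\le\nu^{-2}q(Y-DZ,Y-DZ)+q(Z,Z).
\end{equation}

Let $a$ be even in $p$. By \eqref{qR} and the triangle inequality for $q^{1/2}$, we may replace $DZ$ in \eqref{var1} by $M(\frac\IU\hbar[h,\hat a])$, which belongs to $M(\cS_2)$. Then \eqref{qlim} gives
\begin{equation}\label{cl1}
\liminf_{N\to\infty}y\cdot\chi_N^\lambda(\nu)y\ge2(\dot f,\dot a)_\Sigma-\nu^2\|\dot a\|_\Sigma^2-\|\ddot a\|_\Sigma^2-\lambda\sum_\beta(f_\beta,\ddot a)_\Sigma^2 .
\end{equation}
If $\lambda=0$ there is no remainder, and \eqref{var2} gives, for every $a\in\cS$,
\begin{equation}\label{cl2}
\limsup_{N\to\infty}y\cdot\chi_N^0(\nu)y\le\nu^{-2}\|\dot f-\ddot a\|_\Sigma^2+\|\dot a\|_\Sigma^2 .
\end{equation}

\medskip\noindent{\it Step 5. Choice of the test symbols.}
By approximation, \eqref{cl1} and \eqref{cl2} hold for real $a\in C^2$, with $a$ even in the case of \eqref{cl1}. For a smooth real function $g$ on phase space, consider the $C^2$ functions
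\[
a_T=\frac1{2\nu}\int_{-T}^Te^{-\nu|t|}\,T_tg\Rd t .
\]
If $g$ is even in $p$, then so is $a_T$, by time reversal. As $T\to\infty$, $\dot a_T$ and $\ddot a_T$ converge uniformly on $\Sigma$ to $(\cA^2+\nu^2)^{-1}\dot g$ and $(\cA^2+\nu^2)^{-1}\ddot g=-\Theta_\nu g$. We may therefore use $a=(\cA^2+\nu^2)^{-1}g$ in both inequalities.

In \eqref{cl1} take $g=\sum_\beta y'_\beta f_\beta$, and write $\chi=\chi^r(\nu)$. Then
\[
(\dot f,\dot a)_\Sigma=y\cdot\chi y',\qquad \nu^2\|\dot a\|_\Sigma^2+\|\ddot a\|_\Sigma^2=y'\cdot\chi y',\qquad (f_\beta,\ddot a)_\Sigma=-(\chi y')_\beta .
\]
For $y'=(1+\lambda\chi)^{-1}y$ the right-hand side of \eqref{cl1} equals $y\cdot\chi(1+\lambda\chi)^{-1}y$. This proves \eqref{resp1}.

In \eqref{cl2} take $g=-\dot f=-p\cdot\nabla f$. Then $\dot a=\Theta_\nu f$ and $\ddot a=\Theta_\nu\dot f$, and the right-hand side equals
\[
\big(f,(\nu^2\cA^2+\cA^4)(\cA^2+\nu^2)^{-2}f\big)_\Sigma=y\cdot\chi y .
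\]
This proves \eqref{resp2}. \qed

\subsection{Proof of Lemma~\ref{trial}}
We select finitely many modes in $\kk$, solve the harmonic problem for them, and transfer its ground state to the fermions. Fix integers $r,J\ge1$ and numbers $\delta,\theta,\kappa>0$. We start from a subsequence along which $\cE_N$ tends to its upper limit.

\medskip\noindent{\it Step 1. Selection of modes.}
For $i,j\ge1$ let
\[
P_i^+=P^\perp\one\big((i-1)\delta\le\tilde h<i\delta\big),\qquad P_j^-=P\,\one\big((j-1)\delta\le-\tilde h<j\delta\big),
\]
and put $h_\delta=\sum_ii\delta P_i^+-\sum_jj\delta P_j^-$. By \eqref{K},
\[
K\le K_\delta:=\dG(h_\delta)-\Tr Ph_\delta .
\]
The operator $\Omega_\delta B=[h_\delta,B]$ on $\kk$ commutes with $\Omega$ and satisfies $\Omega\le\Omega_\delta\le\Omega+2\delta$.

For each pair $i,j\le J$, diagonalize the real Gram matrix in $\kk$ of the $r$ operators $P_i^+f_\alpha P_j^-$, $\alpha\le r$. Each unit eigenvector $y$ with eigenvalue $t\ge\theta$ gives a mode
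\[
t^{-1/2}P_i^+\Big(\sum_{\alpha\le r}y_\alpha f_\alpha\Big)P_j^- .
\]
Call these modes $B_1,\dots,B_I$, where $I\le rJ^2$. They are real and orthonormal in $\kk$. By \eqref{fa} their operator norms are at most $(w(0)/\theta)^{1/2}$. Moreover $\Omega_\delta B_l=\omega_lB_l$, with $\omega_l=(i+j)\delta>0$ for the pair to which $B_l$ belongs.

Let $v_\alpha^N\in\R^I$ have the components $\langle B_l,g_\alpha\rangle_\kk$. On the blocks with $i>J$ or $j>J$ we have $\Omega\ge J\delta$. Hence Lemma~\ref{reference} gives
\begin{equation}\label{lost}
\sum_{\alpha\le r}\big(\|g_\alpha\|_\kk^2-|v_\alpha^N|^2\big)\le rJ^2\theta+\frac C{J\delta},
\end{equation}
with $C$ independent of the parameters. Pass to a further subsequence on which $I$ and $\omega=\operatorname{diag}(\omega_l)$ are constant and $v_\alpha^N\to v_\alpha$ for every $\alpha$. Define the $r\times r$ matrix
\[
\chi^v(\nu)_{\alpha\beta}=v_\alpha\cdot2\omega(\omega^2+\nu^2)^{-1}v_\beta .
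\]
The function $t\mapsto2t/(t^2+\nu^2)$ has Lipschitz constant $2\nu^{-2}$. Bessel's inequality, \eqref{chi0} and \eqref{resp2} therefore give the matrix inequality
\begin{equation}\label{chiv}
\chi^v(\nu)\le\chi^r(\nu)+4\beta_0\delta\nu^{-2}.
\end{equation}

\medskip\noindent{\it Step 2. The harmonic problem.}
On the bosonic Fock space over $\mathbb C^I$, with annihilation operators $b_l$, let
\[
\phi(v)=\sum_lv_l(b_l+b_l^*),\qquad \mathbb B=\sum_l\omega_lb_l^*b_l+\frac12\sum_{\alpha\le r}\phi(v_\alpha)^2 .
\]
In the coordinates $(b_l+b_l^*)/\sqrt{2\omega_l}$, this is a harmonic oscillator with frequency matrix
\[
\Lambda=\Big(\omega^2+2\sum_{\alpha\le r}\omega^{1/2}v_\alpha v_\alpha^{T}\omega^{1/2}\Big)^{1/2}\ge\omega .
\]
Since $\int_0^\infty\log\frac{s^2+\nu^2}{t^2+\nu^2}\Rd\nu=\pi(s-t)$ for $s,t\ge0$, its ground state energy is
\[
\frac12\Tr(\Lambda-\omega)=\frac1{2\pi}\int_0^\infty\log\det(1+\chi^v(\nu))\Rd\nu\le\cE_{\rm xc}+r\sqrt{\beta_0\delta}.
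\]
The last step uses \eqref{chiv} and $\det(1+\chi^r+t)\le(1+t)^r\det(1+\chi^r)$ for $t\ge0$. For real $v$, the Gaussian ground state $\psi_0$ satisfies
\[
\|\phi(v)\psi_0\|^2=v\cdot\omega^{1/2}\Lambda^{-1}\omega^{1/2}v\le|v|^2 .
\]
Truncate $\psi_0$ to at most $\ell$ quanta and normalize. For large $\ell$ this gives a unit vector $\psi$ such that
\begin{equation}\label{psi}
\langle\psi,\mathbb B\psi\rangle\le\cE_{\rm xc}+r\sqrt{\beta_0\delta}+\kappa,\qquad\|\phi(v)\psi\|^2\le2|v|^2\quad\text{for all }v\in\R^I .
\end{equation}

\medskip\noindent{\it Step 3. The trial state.}
The vector $\psi$ is a polynomial of degree at most $\ell$ in $b_1^*,\dots,b_I^*$ applied to the vacuum. Let $\Psi$ be the same polynomial in $c^*(B_1),\dots,c^*(B_I)$ applied to $\Phi$. Then $\cN\le\ell$ on $\Psi$.

Consider a product of a fixed number of operators $c(B)$ and $c^*(B)$, where each $B$ is bounded uniformly in $N$, both in $\kk$ and in operator norm. To compute its expectation in $\Phi$, move the annihilation operators to the right. By \eqref{ccr} and \eqref{cb}, the result is given by the bosonic Wick rule up to $O(n^{-1})$. We also have $[K_\delta,c^*(B_l)]=\omega_lc^*(B_l)$ and $K_\delta\Phi=0$. Therefore
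\[
\|\Psi\|\to1,\qquad \langle\Psi,K\Psi\rangle\le\langle\Psi,K_\delta\Psi\rangle\to\sum_l\omega_l\|b_l\psi\|^2,
\]
and, for each fixed $\alpha$, the operator $X_\alpha'=c(g_\alpha)+c^*(g_\alpha)$ satisfies
\begin{equation}\label{wick}
\|X'_\alpha\Psi\|^2=\|\phi(v_\alpha)\psi\|^2+\|g_\alpha\|_\kk^2-|v_\alpha^N|^2+o(1).
\end{equation}

\medskip\noindent{\it Step 4. Evaluation of the energy.}
By \eqref{split}, $X_\alpha=X_\alpha'+m_\alpha+n^{-1/2}G(f_\alpha)$. Parseval's identity in $L^2(\hat w)$ and \eqref{cb} give
\[
\sum_\alpha\|G(f_\alpha)\Psi\|^2=\int\|G(e^{\IU k\cdot x})\Psi\|^2\,\hat w(\mathrm dk)\le4\ell^2w(0)\|\Psi\|^2 .
\]
Together with Lemma~\ref{reference}, this shows that
\[
\sum_\alpha\|X_\alpha\Psi\|^2=\sum_\alpha\|X_\alpha'\Psi\|^2+o(1).
\]
Take $r'>r$ and split the last sum in three parts. For $\alpha\le r$ use \eqref{wick} and \eqref{lost}. For $r<\alpha\le r'$, \eqref{wick} and \eqref{psi} bound each term by $2\|g_\alpha\|_\kk^2+o(1)$. For $\alpha>r'$, \eqref{cb} bounds each term by $4(\ell+1)\|g_\alpha\|_\kk^2\|\Psi\|^2$. The variational principle gives
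\[
\limsup_{N\to\infty}\cE_N\le\cE_{\rm xc}+r\sqrt{\beta_0\delta}+\kappa+rJ^2\theta+\frac C{J\delta}+\beta_r+2(\ell+1)\beta_{r'} .
\]
Let $r'\to\infty$, which removes the only term containing $\ell$. Then let $\kappa\to0$, $\theta\to0$, $J\to\infty$, $\delta\to0$ and $r\to\infty$, in this order. \qed

\appendix

\section{Which Slater determinant?}\label{app}
If the Fermi level is degenerate, $\gamma$ need not be a projection, and an arbitrary filling of the level may give large $m_\alpha$. We prove Lemma~\ref{reference} by first bounding the fluctuations for any filling, and then constructing a good one. Only the first statement of Lemma~\ref{levels} is used.

\subsection{Bounds on the fluctuations}
The $f$-sum rule reads
\begin{equation}\label{fsum}
2\langle g_\alpha,\Omega g_\alpha\rangle_\kk=n^{-1}\Tr\big(P[f_\alpha,[\tilde h,f_\alpha]]\big)=N^{-1}\Tr\big(P|\nabla f_\alpha|^2\big).
\end{equation}
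By \eqref{fa}, its sum over $\alpha$ is $-\Delta w(0)$. Next consider
\[
t_r=\sum_{\alpha>r}\big(f_\alpha^2+|\nabla f_\alpha|^2\big).
\]
By \eqref{fa} these functions are continuous and uniformly bounded, and they decrease to zero. The convergence is locally uniform by Dini's theorem. Every eigenfunction with $e_j\le1$ satisfies $\int Vu_j^2\le C$, and $V$ tends to infinity. Hence
\begin{equation}\label{tight}
\varepsilon_r:=\sup_N\max_{e_j\le1}\int t_ru_j^2\Rd x\to0\qquad\text{as }r\to\infty .
\end{equation}
Use \eqref{low} for the spectral part $\Omega\le1$ and \eqref{fsum} for the part $\Omega>1$. This gives
\[
\sum_{\alpha>r}\|g_\alpha\|_\kk^2\le n^{-1}\Tr(\Pi_1t_r)+N^{-1}\Tr(Pt_r)\le C\varepsilon_r,
\]
which proves the statement about $\beta_r$.

\subsection{Filling of the Fermi level}
We use a form of the pipage rounding of \cite{AS}. There are at most $Cn$ indices $j$ with $e_j=0$. Their occupation numbers $\gamma_j\in[0,1]$ in $\gamma$ have an integer sum. The vectors
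\[
\mathbf v_j=\Big(\int f_\alpha u_j^2\Rd x\Big)_{\alpha\ge1}\in\ell^2
\]
have norm at most $w(0)^{1/2}$. By \eqref{tight} they lie in a compact subset of $\ell^2$ that does not depend on $N$. Given $\kappa>0$, divide the indices into $R_\kappa$ classes, with $R_\kappa$ independent of $N$, so that $\|\mathbf v_i-\mathbf v_j\|\le\kappa$ within each class.

We change the occupation numbers step by step, starting from $p_j=\gamma_j$, and follow the error $\mathbf e=\sum_j(p_j-\gamma_j)\mathbf v_j$. Suppose that a class contains two indices with $0<p_i,p_j<1$. Replace these numbers by $p_i+s$ and $p_j-s$. Choose the sign of $s$ so that $s\langle\mathbf e,\mathbf v_i-\mathbf v_j\rangle\le0$, and increase $|s|$ until one of the two numbers reaches $0$ or $1$. This preserves $\sum_jp_j$ and increases $\|\mathbf e\|^2$ by at most $\kappa^2$.

After at most $Cn$ steps, each class contains at most one fractional number. The remaining fractional numbers have an integer sum, so they can be rounded to $0$ or $1$ with the sum preserved. This changes $\mathbf e$ by at most $R_\kappa w(0)^{1/2}$. The result defines one of the projections among which $P$ was chosen. By the minimality of $P$,
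\[
\Big(\sum_\alpha m_\alpha^2\Big)^{1/2}\le n^{-1/2}\big(\kappa\sqrt{Cn}+R_\kappa w(0)^{1/2}\big).
\]
Let $N\to\infty$ and then $\kappa\to0$. This completes the proof of Lemma~\ref{reference}. \qed

\end{document}
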